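\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,hyperref}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title{The generic spectrum of the Dirac operator\\ and of the Hodge Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the massless Dirac operator and the Hodge Laplacian on a connected closed oriented Riemannian manifold of dimension $n\ge3$, letting the metric vary in a given conformal class. We prove the analogue of Arnold's transversality conjecture for both operators: outside a set of conformal factors of infinite codimension, any finite collection of nonzero eigenvalues splits under perturbation as freely as the algebraic symmetries of the operator permit. It follows that for a generic metric every nonzero eigenvalue has the least possible multiplicity, in every such dimension and in every form degree, and that the eigenvalues are algebraically independent apart from the coincidences forced by symmetry. If $n\equiv3\pmod4$, the generic Dirac spectrum contains no pair of nonzero eigenvalues $\pm\lambda$. The proof evaluates high order variations of the eigenvalue problem on rapidly oscillating conformal factors and continues the frequencies to the complex null cone.
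\end{abstract}

\tableofcontents

\section{Main results}
\label{main}

This paper carries Uhlenbeck's theorem \cite{Uh} on the generic simplicity of eigenvalues over to spinors and differential forms in all dimensions $n\ge3$. Two circumstances led to it.
\begin{itemize}
\item
Chervova, Downes and Vassiliev \cite{CDV} showed that on a 3-manifold the positive and the negative eigenvalues of the massless Dirac operator have the same two Weyl coefficients. They expected the spectrum to be asymmetric nonetheless for a generic metric. This is an instance of a question which Weyl asymptotics cannot reach: which coincidences between the eigenvalues of a first order system survive every perturbation of the metric?
\item
As far as we know, this question has been answered for spinors and for forms of positive degree only in low dimensions, see Section~\ref{review}. The existing proofs use the first variation of an eigenvalue. This supplies about $n^2$ conditions at a point, whereas the rank of the bundle grows exponentially with $n$.
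\end{itemize}

Let $M$ be a connected closed oriented manifold of dimension $n\ge3$ with a smooth Riemannian metric $g$. We deal with two self-adjoint first order differential operators $A$, each acting on sections of a real Euclidean vector bundle $E$. Each comes with a Laplace type operator $\Delta$, an algebra $\cS$ of bundle endomorphisms (the \emph{symmetries}), a symmetric endomorphism $\Theta$ and an involution $\Gamma$.

\

\textbf{Operator 1.}
Suppose that $M$ carries a spin structure $P$. Let $\Cl_n$ be the real Clifford algebra, $e_j^2=-1$, and let $A$ be the Dirac operator on $E:=P\times_{\mathrm{Spin}(n)}\Cl_n$. Here $\Delta:=A^2$, the algebra $\cS$ is $\Cl_n$ acting by right multiplication, $\Theta:=I$, and $\Gamma$ is the even/odd grading. After complexification $A$ is a direct sum of copies of $D$ and $-D$, where $D$ is the usual massless Dirac operator on complex spinors.

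\

\textbf{Operator 2.}
Put $E:=\bigoplus_{p=0}^{n-1}E_p$, where $E_p:=\Lambda^pT^*M\oplus\Lambda^{p+1}T^*M$, and define on $E_p$
\begin{gather*}
A(\omega,\eta):=(\delta\eta,d\omega),\qquad
\Gamma(\omega,\eta):=(\omega,-\eta),\\
\Theta(\omega,\eta):=\bigl((n-2p)\,\omega,\,-(n-2p-2)\,\eta\bigr).
\end{gather*}
Here $\Delta:=d\delta+\delta d$ is the Hodge Laplacian. The algebra $\cS$ is generated by the projections onto the $E_p$ and by the map
\begin{equation}
\label{J}
J:E_p\to E_{n-1-p},\qquad J(\omega,\eta):=(*\eta,(-1)^{p+1}{*\omega}).
\end{equation}
For $\lambda>0$ the map $\omega\mapsto(\omega,\lambda^{-1}d\omega)$ identifies the coexact $p$-forms satisfying $\Delta\omega=\lambda^2\omega$ with the $\lambda$-eigenspace of $A$ on $E_p$. So $A$ encodes the whole nonzero spectrum of the Hodge Laplacian.

\

In both cases $\cS$ is closed under transposition and commutes with $A$, $\Delta$ and $\Theta$. The involution $\Gamma$ anticommutes with $A$, commutes with $\Delta$ and $\Theta$, and satisfies $\Gamma\cS\Gamma=\cS$. It is therefore enough to look at the positive eigenvalues of $A$. These are isolated and have finite multiplicity. For a real $f\in C^\infty(M)$, the operator associated with the metric $e^{2f}g$ is unitarily equivalent to
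\begin{equation}
\label{Af}
A_f:=e^{-f\Theta/2}A\,e^{-f\Theta/2}
\end{equation}
by a bundle map which respects $\cS$, $\Theta$ and $\Gamma$. Appendix~\ref{app} collects these standard facts.

Two objects will be studied.

\

\textbf{Object 1.}
The first is the \emph{eigenspace} $V(f,\lambda):=\ker(A_f-\lambda)$, $\lambda>0$, regarded as a module over $\cS$. For a finite-dimensional module $V$ we denote by $\Sym V$ the space of symmetric endomorphisms of $V$ which commute with $\cS$. Suppose that $V$ contains the $j$th irreducible module $k_j$ times and that the commutant of this module has real dimension $\beta_j\in\{1,2,4\}$. Then
\begin{equation}
\label{dimSym}
\dim\Sym V=\sum_j\bigl(k_j+\tfrac12\beta_jk_j(k_j-1)\bigr).
\end{equation}
In particular, $\dim\Sym V=1$ if and only if $V$ is irreducible.

\

\textbf{Object 2.}
The second is the \emph{first variation}. Let $\lambda_1,\ldots,\lambda_s$ be distinct positive eigenvalues of $A_f$ and let $\Pi_a$ be the orthogonal projection onto $V(f,\lambda_a)$. When $f$ is varied in the direction $h$, the splitting of $\lambda_a$ is governed to first order by $-\lambda_a\Pi_ah\Theta\Pi_a$. This leads to the linear map
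\begin{equation}
\label{firstvar}
C^\infty(M)\to\bigoplus_{a=1}^s\Sym V(f,\lambda_a),
\qquad h\mapsto(\Pi_ah\Theta\Pi_a)_{a=1}^s .
\end{equation}

\begin{definition}
The conformal factor $f$ is \emph{transversal} if the map (\ref{firstvar}) is onto for every finite collection of distinct positive eigenvalues of $A_f$.
\end{definition}

\begin{definition}
\label{codim}
A set $Z\subset C^\infty(M)$ has \emph{codimension at least $c$} if it is covered by countably many sets $\operatorname{pr}\Sigma$. Here $\Sigma$ is a smooth submanifold of $C(M)\times\R^d$ of finite codimension not less than $c+d$, the number $d$ may depend on $\Sigma$, and $\operatorname{pr}$ is the projection onto $C(M)$. If this holds for every $c$, then $Z$ has \emph{infinite codimension}.
\end{definition}

The word \emph{generic} will mean ``belonging to a residual set in the $C^\infty$ topology''. A generic compact family of conformal factors with fewer than $c$ parameters misses a given set of codimension at least $c$, see Lemma~\ref{families}.

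\

\textbf{Result 1.}
The central result is transversality.

\begin{theorem}
\label{T1}
For each of Operators 1 and 2, and for every metric $g$, the conformal factors which are not transversal form a set of infinite codimension.
\end{theorem}

\textbf{Result 2.}
Consequently, multiplicities obey the von Neumann--Wigner count \cite{NW} for matrices with symmetry algebra $\cS$.

\begin{theorem}
\label{T2}
The following hold for each of Operators 1 and 2.
\begin{itemize}
\item[a)]
The set of $f$ for which $\dim\Sym V(f,\lambda)=k$ for some $\lambda>0$ has codimension at least $k-1$. Near a transversal $f$ of this kind, the conformal factors for which $\lambda$ does not split form a submanifold of codimension exactly $k-1$.
\item[b)]
For generic $f$ all eigenspaces $V(f,\lambda)$, $\lambda>0$, are irreducible, and the distinct positive eigenvalues are algebraically independent over $\mathbb{Q}$.
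\end{itemize}
\end{theorem}

\textbf{Result 3.}
In classical language this reads as follows. Put $\beta:=1$ if $n\equiv0,6,7$, $\ \beta:=2$ if $n\equiv1,5$, and $\beta:=4$ if $n\equiv2,3,4\pmod8$.

\begin{theorem}
\label{T3}
Let $M$ be a connected closed spin manifold of dimension $n\ge3$. For a generic metric in any conformal class the massless Dirac operator $D$ has the following properties.
\begin{itemize}
\item[a)]
Every nonzero eigenvalue has complex multiplicity $2$ if $n\equiv2,3,4\pmod8$, and $1$ otherwise.
\item[b)]
If $n\equiv3\pmod4$ and $\lambda\ne0$ is an eigenvalue, then $-\lambda$ is not.
\item[c)]
The distinct absolute values of the nonzero eigenvalues are algebraically independent over $\mathbb{Q}$.
\end{itemize}
Moreover, a) holds for all members of a generic compact family of metrics in the class which depends on at most $\beta$ parameters.
\end{theorem}

\begin{theorem}
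\label{T4}
Let $M$ be a connected closed oriented manifold of dimension $n\ge3$. For a generic metric in any conformal class the Hodge Laplacian has the following properties.
\begin{itemize}
\item[a)]
For $0\le p\le(n-1)/2$ its eigenvalues on coexact $p$-forms are simple, except when $n=2p+1\equiv1\pmod4$, in which case they are all double.
\item[b)]
The spectra for different $p$ in this range are disjoint, and their union is algebraically independent over $\mathbb{Q}$.
\end{itemize}
In particular, the nonzero eigenvalues on $q$-forms are simple unless $q=n/2$, or $n\equiv1\pmod4$ and $q=(n\pm1)/2$.
\end{theorem}

Some comments on these statements are in order.
\begin{itemize}
\item
All the double eigenvalues in Theorems \ref{T3} and \ref{T4} are forced, for every metric, by charge conjugation or by the Hodge star.
\item
The exceptional set in Theorem~\ref{T1} need not be empty. On the round sphere, the first variation of the $j$th eigenvalue of the scalar Laplacian has rank $O(j^n)$, while its target has dimension of order $j^{2n-2}$.
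\item
Nothing is claimed about the eigenvalue zero, whose multiplicity for $D$ and for the Hodge Laplacian is a conformal invariant. Nor do we treat $n=2$, where the complex null cone is reducible and our argument does not apply.
\end{itemize}

The idea of the proof is the following. If transversality failed persistently, then a certain linear combination of the variations of the eigenvalue problem would vanish to all orders. The $m$th variation is a sum over all orderings of $m$ perturbations. For rapidly oscillating perturbations this sum becomes a rational function of the frequencies (Section~\ref{osc}). A suitable pole of this function comes from just one ordering and its reverse (Section~\ref{null}). Ordered products, unlike symmetrised ones, are readily shown to span a full matrix algebra, and this gives a contradiction (Sections \ref{keyproof} and \ref{proofT1}).

\section{Reduction to a finite-dimensional problem}
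\label{reduction}

The substitution $\psi=e^{f\Theta/2}u$ turns $A_f\psi=\lambda\psi$ into $Au=\lambda e^{f\Theta}u$. The latter equation makes sense for all $f\in C(M)$.

Fix a smooth $f_0$ and distinct positive eigenvalues $\lambda_1,\ldots,\lambda_s$ of $A_{f_0}$. Put $U_a:=\ker(A-\lambda_ae^{f_0\Theta})$ and let $P_a$ be the orthogonal projection onto $U_a$. The operator $A-\lambda_ae^{f_0\Theta}$ is self-adjoint and Fredholm, so adding $P_a$ makes it invertible. Hence
\begin{align*}
R_a(f,z)&:=(A-ze^{f\Theta}+P_a)^{-1},\\
H_a(f,z)&:=(P_aR_a(f,z)-I)\big|_{U_a}\in\Sym U_a
\end{align*}
are analytic functions of $(f,z)\in C(M)\times\R$ near $(f_0,\lambda_a)$. A \emph{patch} is a neighbourhood of $(f_0,\lambda_1,\ldots,\lambda_s)$ in $C(M)\times\R^s$ on which all the $R_a(f,z_a)$ exist and the $z_a$ are positive and distinct.

\begin{lemma}
\label{patch}
Let $(f,z_1,\ldots,z_s)$ be a point of the patch with $f$ smooth. Then $\dim V(f,z_a)=\dim U_a$ if and only if $H_a(f,z_a)=0$. In this case
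\[
\iota_a:=e^{f\Theta/2}R_a(f,z_a)\big|_{U_a}:U_a\to V(f,z_a)
\]
is an isomorphism of $\cS$-modules, and
\begin{equation}
\label{dH}
(\partial_fH_a)\,h=z_a\,\iota_a^*\,h\Theta\,\iota_a,
\qquad
\partial_zH_a=\iota_a^*\iota_a .
\end{equation}
\end{lemma}

\emph{Proof\ }
If $(A-z_ae^{f\Theta})u=0$, then $u=R_aP_au$, so $P_au\in\ker H_a$. Conversely, if $v\in\ker H_a$ and $u:=R_av$, then $(A-z_ae^{f\Theta})u=v-P_aR_av=0$. Thus $R_a$ maps $\ker H_a$ bijectively onto $\ker(A-z_ae^{f\Theta})$. All the operators involved commute with $\cS$. Formulae (\ref{dH}) follow by differentiating the inverse.~$\square$

\

At a point where all the $H_a$ vanish, formula (\ref{dH}) shows that the map (\ref{firstvar}) is onto if and only if $(\partial_fH_a)_{a=1}^s$ is onto.

Fix $s$ and the dimensions of the $s$ eigenspaces. The corresponding tuples $(f,z_1,\ldots,z_s)$ form a subset of a separable metric space, so they are covered by countably many patches centred at such tuples. In each of these patches they satisfy $H_a=0$ for all $a$. This lets us work in one patch at a time.

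\section{Rapidly oscillating perturbations}
\label{osc}

In Sections \ref{osc}--\ref{keyproof} the metric is an arbitrary fixed one. We complexify $E$ and extend all real multilinear expressions complex multilinearly.

\subsection{Parametrices}

Operator 2 is not elliptic, but it satisfies $A^3=A\Delta=\Delta A$, and therefore
\[
(A-\lambda)(\lambda^2+\lambda A+A^2-\Delta)=\lambda(\Delta-\lambda^2).
\]
Writing $(\Delta-\lambda^2)^{-1}$ for a pseudodifferential parametrix, put
\begin{equation}
\label{Q}
Q(\lambda):=
\begin{cases}
(\Delta-\lambda^2)^{-1}(A+\lambda)&\text{for Operator 1},\\
(\Delta-\lambda^2)^{-1}(\lambda^2+\lambda A+A^2-\Delta)&\text{for Operator 2}.
\end{cases}
\end{equation}
For $\lambda\ne0$ a two-sided parametrix of $A-\lambda$ is given by $Q(\lambda)$ in the first case and by $\lambda^{-1}Q(\lambda)$ in the second. If $A-\lambda$ plus a smoothing operator has a bounded inverse, then this inverse differs from the parametrix by a smoothing operator.

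Let $\sigma(\xi)$ be the principal symbol of $A$ at a point $x$. Since $A$ is real and symmetric, $\sigma(-\xi)=\sigma(\xi)^T$. We write $\xi\cdot\eta$ for the complex bilinear extension of the metric at $x$, and $\xi^2:=\xi\cdot\xi$. Put
\begin{equation}
\label{rho}
\rho(\xi,\lambda):=\frac{N(\xi,\lambda)}{\xi^2-\lambda^2},
\qquad
N(\xi,\lambda):=
\begin{cases}
\sigma(\xi)+\lambda,\\
\lambda^2+\lambda\sigma(\xi)+\sigma(\xi)^2-\xi^2,
\end{cases}
\end{equation}
for Operators 1 and 2 respectively. The function $\rho$ is homogeneous in $(\xi,\lambda)$ of degree $-\nu$, where $\nu=1$ for Operator 1 and $\nu=0$ for Operator 2.

\begin{lemma}
\label{wkb}
Let $u$ be a smooth section with compact support in a coordinate chart and let $\zeta\in\R^n\setminus\{0\}$. Then, as $\tau\to+\infty$,
\[
Q(\lambda)\bigl(e^{i\tau x^\alpha\zeta_\alpha}u\bigr)\sim
e^{i\tau x^\alpha\zeta_\alpha}\sum_{j=0}^\infty\tau^{-\nu-j}\sum_{r=0}^j\lambda^rL_{j,r}u
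\]
in $C^\infty$. Here $L_{j,r}$ is a differential operator of order at most $j-r$ which does not depend on $\lambda$. Its symbol of order $j-r$ is the coefficient of $\lambda^r$ in the term of degree $j$ of the Taylor expansion of $\rho(\zeta+\eta,\lambda)$ in $(\eta,\lambda)$.
\end{lemma}

\emph{Proof\ }
An expansion exists by \cite[Theorem 18.1]{Sh}, and it can be found by formal inversion. Count $\lambda$ as an operator of order one. Conjugation by the exponential turns $\Delta-\lambda^2$ into $\tau^2\zeta^2+\tau\Delta_1+\Delta_2$, where $\Delta_1$ and $\Delta_2$ have orders 1 and 2 and leading symbols $2\zeta\cdot\eta$ and $\eta^2-\lambda^2$. The second factor in (\ref{Q}) is treated in the same way. It remains to expand the inverse in a geometric series and to recall that leading symbols multiply under composition.~$\square$

\subsection{Admissible families}

\begin{definition}
An \emph{admissible family} of length $m\ge1$ consists of functions
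\[
h_j(x)=\varphi_j(x)\,e^{i\tau x^\alpha(\xi_j)_\alpha},\qquad j=1,\ldots,m,
\]
where the smooth $\varphi_j$ have compact support in one coordinate chart and the frequencies $\xi_j\in\R^n$ satisfy the following condition. The sum $\xi_I:=\sum_{j\in I}\xi_j$ is zero for $I=\{1,\ldots,m\}$ and nonzero for every other nonempty $I$.
\end{definition}

We write $h_I:=\prod_{j\in I}h_j$.

\begin{lemma}
\label{negligible}
Let $I$ be a nonempty proper subset of $\{1,\ldots,m\}$. Let $X$ be a product of parametrices of operators $A-\lambda$, $\lambda\ne0$, of fixed smooth bundle endomorphisms, and of the functions $h_j$, $j\in I$, each of the latter occurring once. Then $\tr(XC)=O(\tau^{-\infty})$ for every finite rank operator $C$ with smooth kernel.
\end{lemma}

\emph{Proof\ }
Apply the factors of $X$ to a smooth section one after another. Suppose that the $h_j$ with $j\in I'$ have been used, $I'\ne\emptyset$. By Lemma~\ref{wkb} the result is, up to $O(\tau^{-\infty})$, an exponential of frequency $\tau\xi_{I'}\ne0$ times an amplitude bounded in $C^\infty$. The final frequency $\tau\xi_I$ is nonzero, so pairing with a smooth section gives $O(\tau^{-\infty})$.~$\square$

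\

Let $\lambda_1,\ldots,\lambda_s$ be distinct positive eigenvalues of $A$ and let $R_a$ be a parametrix of $A-\lambda_a$. Take $C_a\in\Sym\ker(A-\lambda_a)$, extended by zero to the orthogonal complement. For small $f\in C(M)$ put
\begin{equation}
\label{Phi}
\Phi(f):=\sum_{a=1}^s\tr\bigl(\lambda_aw\,(I-\lambda_aR_aw)^{-1}C_a\bigr),
\qquad w:=e^{f\Theta}-I,
\end{equation}
and let $\Phi^{(m)}$ be the $m$th derivative of $\Phi$ at $f=0$. The next statement is the core of the paper.

\begin{theorem}
\label{key}
If $\Phi^{(m)}(h_1,\ldots,h_m)=O(\tau^{-\infty})$ for every $m\ge1$ and every admissible family, then $C_1=\ldots=C_s=0$.
\end{theorem}

\subsection{Local form of the hypothesis}

Assume the hypothesis of Theorem~\ref{key}. For an admissible family put
\begin{equation}
\label{B}
B(\lambda):=\sum h_{I_k}\Theta^{|I_k|}\,Q(\lambda)\,h_{I_{k-1}}\Theta^{|I_{k-1}|}\cdots Q(\lambda)\,h_{I_1}\Theta^{|I_1|}.
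\end{equation}
For Operator 2 the sum runs over all ordered partitions $(I_1,\ldots,I_k)$ of $\{1,\ldots,m\}$ into nonempty sets. For Operator 1 we keep only the partitions with $k=m$. We claim that
\begin{equation}
\label{hyp}
\sum_{a=1}^s\lambda_a^\mu\tr\bigl(B(\lambda_a)C_a\bigr)=O(\tau^{-\infty}),
\end{equation}
where $\mu=m$ for Operator 1 and $\mu=1$ for Operator 2.

Smoothing operators contribute $O(\tau^{-\infty})$, because each $R_a$ acts on a section of nonzero frequency. So for Operator 2 the left-hand side of (\ref{hyp}) is $\Phi^{(m)}(h_1,\ldots,h_m)+O(\tau^{-\infty})$. For Operator 1 the derivative $\Phi^{(m)}$ also contains the terms with $k<m$. Grouped by the underlying unordered partition, these are expressions (\ref{hyp}) for the shorter admissible families $h_{I_1},\ldots,h_{I_k}$. The claim follows by induction on $m$.

By Lemma~\ref{wkb},
\[
B(\lambda)\sim\sum_{j=0}^\infty\tau^{-\nu(m-1)-j}\sum_{r=0}^j\lambda^rB_{j,r}
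\]
on smooth sections, where $B_{j,r}$ is a differential operator of order at most $j-r$. Its symbol of order $j-r$ is $\varphi_1\cdots\varphi_m\,b_{j,r}(x,\eta)$, where $\sum_r\lambda^rb_{j,r}$ is the term of degree $j$ in the Taylor expansion in $(\eta,\lambda)$ of
\begin{equation}
\label{b}
\sum\Theta^{|I_k|}\,\rho(\xi_{I_1\cup\ldots\cup I_{k-1}}+\eta,\lambda)\,\Theta^{|I_{k-1}|}\cdots\rho(\xi_{I_1}+\eta,\lambda)\,\Theta^{|I_1|}.
\end{equation}

From now on $m$ is odd. Modulo smoothing operators we have $\Gamma Q(\lambda)\Gamma=(-1)^\nu Q(-\lambda)$. Hence $\Gamma B_{j,r}\Gamma=(-1)^rB_{j,r}$, and $B_{j,r}A^r$ commutes with $\Gamma$. Put
\begin{equation}
\label{C}
\cC:=\sum_{a=1}^s\lambda_a^\mu\,(C_a+\Gamma C_a\Gamma).
\end{equation}
Since $\lambda_a^rC_a=A^rC_a$, formula (\ref{hyp}) gives
\begin{equation}
\label{local}
\sum_{r=0}^j\tr\bigl(B_{j,r}A^r\cC\bigr)=0,\qquad j=0,1,2,\ldots.
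\end{equation}
The operator $\cC$ is symmetric, has finite rank and a smooth kernel, and commutes with $A$, $\Delta$, $\Gamma$ and $\cS$. As $\Gamma C_a\Gamma$ acts on the eigenspace of $-\lambda_a$, we have $\cC=0$ only if all the $C_a$ vanish. So it suffices to prove that $\cC=0$ for one odd $m$.

\section{Complex null frequencies}
\label{null}

We identify operators with their integral kernels. A smooth kernel $K(x,y)$ is said to \emph{vanish to order $l$} if all its derivatives of order less than $l$ vanish everywhere on the diagonal. In this case, in local coordinates and a local orthonormal frame of $E$,
\[
K(x+v,x)=\kappa_x(v)+O(|v|^{l+1}),
\]
where $\kappa_x$ is a matrix-valued homogeneous polynomial of degree $l$. The kernel vanishes to order $l+1$ if and only if all the $\kappa_x$ are zero. If $K$ is symmetric, then
\begin{equation}
\label{sym}
\kappa_x(-v)=\kappa_x(v)^T.
\end{equation}

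\begin{lemma}
\label{ucp}
Let $K$ be a symmetric finite rank operator with smooth kernel which commutes with $\Delta$. If $K$ vanishes to every order, then $K=0$.
\end{lemma}

\emph{Proof\ }
The component of $K$ in an eigenspace of $\Delta$ is obtained by applying a polynomial in $\Delta$ to $K$, so it also vanishes to every order. For fixed $y$ the columns of this component are eigensections of $\Delta$ with a zero of infinite order at $y$. By Aronszajn's theorem \cite{Aro}, an eigensection of a Laplace type operator on a connected manifold which has such a zero vanishes identically.~$\square$

\

Fix $x$ and identify vectors and covectors at $x$ by means of the metric. Call $\zeta\in\C^n$ \emph{null} if $\zeta^2=0$. For null $\zeta$ put $N(\zeta):=N(\zeta,0)$. Thus $N(\zeta)=\sigma(\zeta)$ for Operator 1 and $N(\zeta)=\sigma(\zeta)^2$ for Operator 2, and in both cases $N(-\zeta)=N(\zeta)^T$. For null $\zeta_1,\ldots,\zeta_{m-1}$ put
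\begin{equation}
\label{Omega}
\Omega:=\Theta\,N(\zeta_{m-1})\,\Theta\,N(\zeta_{m-2})\cdots\Theta\,N(\zeta_1)\,\Theta .
\end{equation}

\begin{lemma}
\label{residue}
Let $m\ge3$. Let $K$ and $K^\sharp$ be smooth kernels which vanish to order $l$, with $K$ symmetric. Suppose that
\begin{equation}
\label{reshyp}
\tr(B_{l,0}K)+\sum_{r=1}^l\tr\bigl(B_{l,r}A^rK^\sharp\bigr)=0
\end{equation}
for all admissible families of length $m$. Then
\begin{equation}
\label{resconc}
\tr\bigl(\Omega\,\kappa_x(\zeta_\alpha+\zeta_\beta)\bigr)=0
\end{equation}
for all $x\in M$, all null $\zeta_1,\ldots,\zeta_{m-1}$ and all indices $\alpha$, $\beta$.
\end{lemma}

\emph{Proof\ }
We proceed in four steps.

\emph{Step 1: localisation.}
The operators $B_{l,r}A^r$ have order at most $l$. Only their symbols of order $l$ contribute to (\ref{reshyp}), because the kernels vanish to order $l$. The product $\varphi_1\cdots\varphi_m$ is an arbitrary test function, so at every $x$
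\begin{equation}
\label{pointwise}
\tr\bigl[b_{l,0}(-i\partial_v)\,\kappa_x\bigr]
+\sum_{r=1}^l\tr\bigl[b_{l,r}(-i\partial_v)\,\sigma(-i\partial_v)^r\,\kappa^\sharp_x\bigr]=0 .
\end{equation}
Parametrise the frequencies by their partial sums $\zeta_j:=\xi_1+\ldots+\xi_j$, $j=1,\ldots,m-1$, which are independent variables. The left-hand side of (\ref{pointwise}) is a rational function of these variables, and its denominator is a product of powers of the $\xi_I^2$. It vanishes for admissible real frequencies. Hence it vanishes for all complex $\zeta_j$ for which the $\xi_I^2$ are nonzero, $I$ running through the nonempty proper subsets.

\emph{Step 2: choice of the pole.}
Denoting by $\mathbf{1}_I$ the indicator function of $I$, we have
\[
\xi_I=\sum_{j=1}^{m-1}\bigl(\mathbf{1}_I(j)-\mathbf{1}_I(j+1)\bigr)\,\zeta_j .
\]
If $I$ is an initial segment $\{1,\ldots,j\}$ or a final segment $\{j+1,\ldots,m\}$, then $\xi_I=\pm\zeta_j$. For any other $I$ at least two of the $\zeta_j$ occur. In that case $\xi_I^2$ is not identically zero on the product of $m-1$ null cones, as one sees by keeping just two of the $\zeta_j$ nonzero. This product is an irreducible variety because $n\ge3$. So it is enough to prove (\ref{resconc}) when all the $\zeta_j$ are nonzero and $\xi_I^2\ne0$ for every $I$ other than an initial or final segment. Such tuples are dense.

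Fix such a tuple and arbitrary nonzero $t_1,\ldots,t_{m-1}\in\C$. Deform the tuple linearly so that $\zeta_j(\varepsilon)^2=\varepsilon t_j+O(\varepsilon^2)$. We multiply (\ref{pointwise}) by $\varepsilon^{m-1+l}$ and let $\varepsilon\to0$.

\emph{Step 3: the surviving terms.}
By (\ref{rho}),
\[
\rho(\zeta+\eta,\lambda)=N(\zeta+\eta,\lambda)\sum_{k=0}^\infty
\frac{(-2\zeta\cdot\eta-\eta^2+\lambda^2)^k}{(\zeta^2)^{k+1}} .
\]
So the term of degree $j$ in $(\eta,\lambda)$ is $N(\zeta,0)\,(-2\zeta\cdot\eta)^j/(\zeta^2)^{j+1}$ plus terms whose denominators divide $(\zeta^2)^j$. In particular, all terms containing $\lambda$ are of the second kind.

A factor $\rho(\xi_I+\eta,\lambda)$ in (\ref{b}) is singular as $\varepsilon\to0$ only if $I$ is an initial or a final segment. A summand of (\ref{b}) with $e$ singular factors contributes $O(\varepsilon^{-e-l})$. It can survive only if $e=m-1$. This means that all the $I_j$ are singletons and that each union $I_1\cup\ldots\cup I_j$, $j<m$, is an initial or a final segment. If $I_1=\{1\}$, all these unions contain $1$ and are initial segments. If $I_1=\{m\}$, they are all final segments. Thus only the orderings $(1,\ldots,m)$ and $(m,\ldots,1)$ survive, and they survive only in $b_{l,0}$. We obtain
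\[
\lim_{\varepsilon\to0}\varepsilon^{m-1+l}\,b_{l,0}(\eta)
=\bigl(\Omega+(-1)^l\Omega^T\bigr)
\sum_{l_1+\ldots+l_{m-1}=l}\ \prod_{j=1}^{m-1}\frac{(-2\zeta_j\cdot\eta)^{l_j}}{t_j^{\,l_j+1}},
\]
while the corresponding limit for $b_{l,r}$, $r\ge1$, is zero. The second summand in the bracket comes from the reversed ordering, whose partial sums are $-\zeta_{m-1},\ldots,-\zeta_1$.

\emph{Step 4: conclusion.}
By (\ref{sym}), the matrices $\Omega$ and $(-1)^l\Omega^T$ make equal contributions to (\ref{pointwise}). Different multi-indices $(l_1,\ldots,l_{m-1})$ come with different monomials in the $t_j^{-1}$, and the $t_j$ are arbitrary. Hence
\[
\tr\Bigl(\Omega\prod_{j=1}^{m-1}(\zeta_j\cdot\partial_v)^{l_j}\,\kappa_x\Bigr)=0
\]
for each multi-index separately. As $l!\,\kappa_x(\zeta_\alpha+\zeta_\beta)=(\zeta_\alpha\cdot\partial_v+\zeta_\beta\cdot\partial_v)^l\kappa_x$, this proves (\ref{resconc}).~$\square$

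\section{Proof of Theorem \ref{key}}
\label{keyproof}

We take $m=3k+3$ with $k$ even and sufficiently large, depending only on $n$. In Lemma~\ref{residue} we take $\alpha=k+1$ and $\beta=2k+2$. The other $3k$ null vectors then form three groups of $k$, which vary independently of $\zeta_\alpha$ and $\zeta_\beta$. Note that every real $v\ne0$ is the sum of two nonzero null vectors $(v\pm iv')/2$, where $v'$ is real, orthogonal to $v$ and of the same length.

\subsection{Part 1 of the proof of Theorem \ref{key}: the Dirac operator}

Suppose that $\cC\ne0$. By Lemma~\ref{ucp} there is a largest $l$ such that $\cC$ vanishes to order $l$. By (\ref{local}), Lemma~\ref{residue} applies with $K=K^\sharp=\cC$.

Let $\mathfrak{a}$ and $\mathfrak{a}'$ be the even and odd parts of $\Cl_n\otimes\C$, acting by left multiplication. The kernel $\cC(x,y)$ commutes with right multiplication and with $\Gamma$. So in a local spin frame it takes values in $\mathfrak{a}$, and the same is true of $\kappa_x$.

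Here $\Theta=I$ and $N(\zeta)$ is left multiplication by $i\zeta$. Null vectors span $\C^n$, so for even $k\ge n$ the products of $k$ null vectors span $\mathfrak{a}$. Therefore, for fixed nonzero null $\zeta_\alpha$ and $\zeta_\beta$, the matrices $\Omega$ span $\mathfrak{a}\,\zeta_\beta\,\mathfrak{a}\,\zeta_\alpha\,\mathfrak{a}$. Here and below a product of subspaces means its linear span.

For $\zeta\ne0$ the space $\mathfrak{a}\,\zeta\,\mathfrak{a}$ is invariant under conjugation by $\mathrm{Spin}(n)$. It contains $\zeta$, and $\C^n$ is an irreducible representation of $\mathrm{SO}(n)$ for $n\ge3$, so it contains all vectors. Hence $\mathfrak{a}\,\zeta\,\mathfrak{a}=\mathfrak{a}'$, and the matrices $\Omega$ span $\mathfrak{a}'\mathfrak{a}'=\mathfrak{a}$.

The trace form is nondegenerate on $\mathfrak{a}$, so (\ref{resconc}) gives $\kappa_x(\zeta_\alpha+\zeta_\beta)=0$. Thus $\kappa_x=0$ for all $x$, which contradicts the choice of $l$.~$\square$

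\subsection{Part 2 of the proof of Theorem \ref{key}: differential forms}

Let $E'_q$ and $E''_q$ be the copies of $\Lambda^qT^*M$ in $E$ on which $\Gamma=+1$ and $\Gamma=-1$ respectively. Thus $E_p=E'_p\oplus E''_{p+1}$. Put $\theta_q:=n-2q$. Then $\Theta=\theta_q$ on $E'_q$ and $\Theta=-\theta_q$ on $E''_q$.

\

\emph{Step 1: the kernels $K_q$.}
The operator $\cC$ commutes with $\Gamma$ and with the projections onto the $E_p$. So it is block diagonal, with blocks $\cC'_q$ on $E'_q$ and $\cC''_q$ on $E''_q$. We set $\cC'_n=\cC''_0=0$. The range of $\cC'_q$ consists of coexact forms and that of $\cC''_q$ of exact forms. Commutation with $A$ and $J$ gives
\begin{equation}
\label{intertwine}
d\,\cC'_q=\cC''_{q+1}d,\qquad *\,\cC'_q=\cC''_{n-q}*.
\end{equation}
Define an operator on $q$-forms by
\[
K_q:=\cC'_q-\cC''_q .
\]
It is symmetric, commutes with $\Delta$ and satisfies $*K_q=-K_{n-q}*$.

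It is enough to show that $K_q=0$ for $q<n/2$. Indeed, exact and coexact forms are orthogonal, so this gives $\cC'_q=\cC''_q=0$ for $q\ne n/2$, and then (\ref{intertwine}) disposes of $q=n/2$.

Suppose the contrary. By Lemma~\ref{ucp} there is a largest $l$ such that all the $K_q$ with $q<n/2$ vanish to order $l$. Those with $q>n/2$ then vanish to order $l$ as well. The next two steps rewrite (\ref{local}) in terms of these kernels.

\

\emph{Step 2: the term $r=0$.}
The operators $B_{j,0}$ are the coefficients in the expansion of $B(0)$, which is the $m$th derivative at $f=0$ of $w\,(I-Q(0)w)^{-1}$. This operator is block diagonal. On $q$-forms put $\Pi:=\Delta^{-1}d\delta$ and $u:=e^{\theta_qf}-1$. Modulo smoothing operators,
\[
\begin{array}{lll}
Q(0)=-\Pi,&w=u&\text{on }E'_q,\\[2pt]
Q(0)=-(I-\Pi),\quad&w=-u(1+u)^{-1}\quad&\text{on }E''_q.
\end{array}
\]
So $w\,(I-Q(0)w)^{-1}$ equals $u\,(I+\Pi u)^{-1}$ on $E'_q$, while on $E''_q$ it equals
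\[
-u\,\bigl((1+u)-(I-\Pi)u\bigr)^{-1}=-u\,(I+\Pi u)^{-1}.
\]
Hence the blocks of $B_{j,0}$ on $E'_q$ and $E''_q$ are negatives of each other. The blocks with $q=n/2$ vanish. Degrees $q$ and $n-q$ contribute equally to $\tr(B_{j,0}\cC)$, because $J$ commutes with $B_{j,0}$ and with $\cC$. Therefore
\[
\tr(B_{j,0}\cC)=\tr(B_{j,0}K),
\]
where $K$ acts as $2K_q$ on $E'_q$ for $q<n/2$ and as zero on all other summands.

\

\emph{Step 3: the terms $r\ge1$.}
Let $\pi$ be the projection onto the summands with $q\ne n/2$. Let $K^\sharp$ act as $K_q$ on $E'_q$ and as $-K_q$ on $E''_q$ for $q\ne n/2$, and as zero for $q=n/2$. Since $dK_q=d\,\cC'_q$ and $-\delta K_q=\delta\,\cC''_q$, we have $AK^\sharp=A\cC\pi$. Every summand of (\ref{B}) has a factor $\Theta$ on the left, so $B_{j,r}=\pi B_{j,r}$. Hence
\[
\tr\bigl(B_{j,r}A^r\cC\bigr)=\tr\bigl(B_{j,r}A^r\cC\pi\bigr)=\tr\bigl(B_{j,r}A^rK^\sharp\bigr),\qquad r\ge1.
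\]
Thus (\ref{local}) with $j=l$ takes the form (\ref{reshyp}), and Lemma~\ref{residue} applies.

\

\emph{Step 4: degrees $1\le q<n/2$.}
For null $\zeta$ the matrix $N(\zeta)$ acts on $E'_q$ as $-\zeta\wedge i_\zeta$, where $i_\zeta$ is contraction. This is zero for $q=0$ and, if $\zeta\ne0$, nonzero for $1\le q<n/2$. Put
\[
\mathfrak{a}:=\bigoplus_{1\le q<n/2}\operatorname{End}(\Lambda^q\C^n).
\]
We claim that for large $k$ the products of exactly $k$ matrices $\zeta\wedge i_\zeta$ with null $\zeta$ span $\mathfrak{a}$.

The operator $\zeta\wedge i_\zeta$ is the derivation of the exterior algebra induced by the matrix $\zeta\zeta^T$. For null $\zeta$ these matrices span the trace-free symmetric matrices. So we may take as factors the derivations induced by arbitrary trace-free symmetric matrices.

A trace-free diagonal matrix $(c_1,\ldots,c_n)$ acts on the basis form $e_I$ as multiplication by $c_I:=\sum_{j\in I}c_j$. The linear functionals $c\mapsto c_I$ with $1\le|I|<n/2$ are nonzero and pairwise non-proportional, since proportionality would force two of the sets to be equal or complementary. So for $I\ne I'$ there is a $c$ with $c_I=1$ and $c_{I'}=0$. Multiplying such elements, we obtain the coordinate projection $\pi_I$ onto $e_I$ as a product of any prescribed number $k'\ge2^n$ of factors.

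Suppose that $I'$ is obtained from $I$ by replacing an index $j$ by $j'$, and let $Y$ be the derivation induced by $e_je_{j'}^T+e_{j'}e_j^T$. Then $\pi_{I'}Y\pi_I$ is, up to sign, a matrix unit. Any two sets of equal size are joined by at most $n$ such replacements. Hence every matrix unit of $\mathfrak{a}$ is a product of exactly $k$ factors once $k\ge(n+1)(2^n+1)$. This proves the claim.

The matrix $\Theta$ is a nonzero scalar on each summand of $\mathfrak{a}$. For fixed nonzero null $\zeta_\alpha$ and $\zeta_\beta$, the restrictions of the matrices $\Omega$ therefore span $\mathfrak{a}\,N(\zeta_\beta)\,\mathfrak{a}\,N(\zeta_\alpha)\,\mathfrak{a}=\mathfrak{a}$. By (\ref{resconc}), the kernels $K_q$ with $1\le q<n/2$ vanish to order $l+1$. This range includes $q=1$, because $n\ge3$.

\

\emph{Step 5: degree zero.}
Let $l=0$. The hypothesis of Theorem~\ref{key} with $m=1$ says that $\tr(\Theta\,\cC(x,x))=0$, that is,
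\[
\sum_{q<n/2}\theta_q\tr K_q(x,x)=0 .
\]
By Step 4 this gives $K_0(x,x)=0$.

Let $l\ge1$. By (\ref{intertwine}) we have $dK_0=\cC''_1d=-K_1d$, or, in terms of kernels,
\[
d_xK_0(x,y)=-\delta_yK_1(x,y).
\]
The right-hand side vanishes to order $l$ by Step 4. So all $x$-derivatives of $K_0$ of order $l$ vanish on the diagonal.

In either case $K_0$ vanishes to order $l+1$. Together with Step 4 this contradicts the choice of $l$.~$\square$

\section{Proof of Theorem \ref{T1}}
\label{proofT1}

We work in one patch of Section~\ref{reduction}. Adjoin the variables $C_a\in\Sym U_a$, write $y:=(z_1,\ldots,z_s,C_1,\ldots,C_s)\in\R^d$, and put
\[
G(f,y):=\sum_{a=1}^s\tr\bigl(R_a(f,z_a)\,C_a\bigr),
\qquad
F_h:=(\partial_fG)\,h,\quad h\in C(M).
\]
Let $\mathcal{Y}$ be the set of points $(f,y)$ such that $f$ is smooth, all the $H_a(f,z_a)$ vanish, not all the $C_a$ vanish, and $F_h(f,y)=0$ for every $h$. By Lemma~\ref{patch} and the discussion after it, the non-transversal conformal factors are covered by countably many sets $\operatorname{pr}\mathcal{Y}$. So it suffices to show that, for every $c$, the set $\mathcal{Y}$ is covered by countably many submanifolds of $C(M)\times\R^d$ of codimension~$c$.

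\subsection{Part 1 of the proof of Theorem \ref{T1}}

\begin{lemma}
\label{notflat}
Let $\Sigma$ be a smooth submanifold of finite codimension passing through a point $(f_1,y_1)\in\mathcal{Y}$. Then for some $h$ the Taylor series of $F_h|_\Sigma$ at this point is nonzero.
\end{lemma}

\emph{Proof\ }
Suppose that all these Taylor series vanish. Choose a finite-dimensional complement $\mathcal{N}$ to the tangent space of $\Sigma$. By density we may take $\mathcal{N}\subset C^\infty(M)\times\R^d$. The implicit function theorem gives a smooth map $\chi$ from a neighbourhood of zero in $C(M)$ to $\mathcal{N}$, with $\chi(0)=0$, such that
\[
\gamma(f):=(f_1+f,y_1)+\chi(f)\in\Sigma .
\]
Let $h_1,\ldots,h_m$ be an admissible family. The derivative of order $m-1$ of $F_{h_m}\circ\gamma$ at zero, evaluated on $h_1,\ldots,h_{m-1}$, vanishes. By the chain rule it equals $(\partial_f^mG)(h_1,\ldots,h_m)$ plus finitely many terms which involve $\chi$.

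Each of the latter terms is a derivative of $G$ at $(f_1,y_1)$ in two kinds of directions. The first kind are the $h_j$, $j\in I$, where $m\in I\ne\{1,\ldots,m\}$. The second kind are values of derivatives of $\chi$ on the remaining $h_j$. These values lie in $\mathcal{N}\otimes\C$ and are bounded as $\tau\to+\infty$, because the $h_j$ are bounded in $C(M)$. Expand them in a fixed basis of $\mathcal{N}$.

Now put, with $z_a$ and $C_a$ the components of $y_1$ and $R_a=R_a(f_1,z_a)$,
\[
\tilde R_a:=e^{f_1\Theta/2}R_a\,e^{f_1\Theta/2},
\qquad
\tilde C_a:=e^{f_1\Theta/2}R_aC_aR_a\,e^{f_1\Theta/2}.
\]
The operator $\tilde R_a$ is the inverse of $A_{f_1}-z_a$ plus a smoothing operator, so it is a parametrix of $A_{f_1}-z_a$. A derivative of $R_a$ is a sum of products of $R_a$ and multiplication operators. Hence each term involving $\chi$ is a combination, with bounded coefficients, of traces to which Lemma~\ref{negligible} applies for the metric $e^{2f_1}g$. We conclude that
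\begin{equation}
\label{Gsmall}
(\partial_f^mG)(f_1,y_1)(h_1,\ldots,h_m)=O(\tau^{-\infty}).
\end{equation}

By Lemma~\ref{patch}, $\tilde C_a=\iota_aC_a\iota_a^*$ belongs to $\Sym V(f_1,z_a)$, and not all the $\tilde C_a$ are zero. With $w=e^{f\Theta}-I$, the resolvent identity gives
\[
G(f_1+f,y_1)-G(f_1,y_1)=\sum_{a=1}^s\tr\bigl(z_aw\,(I-z_a\tilde R_aw)^{-1}\tilde C_a\bigr).
\]
This is the function (\ref{Phi}) for the metric $e^{2f_1}g$. So (\ref{Gsmall}) contradicts Theorem~\ref{key}.~$\square$

\subsection{Part 2 of the proof of Theorem \ref{T1}}

We argue by induction on $c$, the case $c=0$ being trivial. Let $\Sigma$ be a submanifold of codimension $c$. It is covered by countably many charts, so we may regard it as an open subset of a separable Banach space. Fix a countable dense set of vectors in this space and a countable dense set of functions $h\in C(M)$. Consider the countably many functions on $\Sigma$ obtained by differentiating one of these $F_h$ finitely many times along these vectors.

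Take a point of $\mathcal{Y}\cap\Sigma$. By Lemma~\ref{notflat} and continuity, one of the chosen $F_h$ has a nonzero derivative at this point. Let $j$ be the least order of such a derivative. Then $j\ge1$, because $F_h=0$ on $\mathcal{Y}$. So one of our functions, a derivative of order $j-1$, vanishes at the point and has nonzero differential there. The point thus lies in the regular part of the zero set of this function, which is a submanifold of codimension $c+1$. Hence $\mathcal{Y}\cap\Sigma$ is covered by countably many submanifolds of codimension $c+1$.~$\square$

\section{Multiplicities and spectral asymmetry}
\label{consequences}

\begin{lemma}
\label{families}
Let $Z$ have codimension at least $c$ and let $X$ be a compact manifold, possibly with boundary, with $\dim X<c$. Then for generic $F\in C^\infty(X\times M)$ we have $F(t,\cdot)\notin Z$ for all $t\in X$. In particular, a set of codimension at least one is meagre.
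\end{lemma}

\emph{Proof\ }
Each submanifold $\Sigma$ in Definition~\ref{codim} is a countable union of sets $\Sigma'$ which are closed in $C(M)\times\R^d$ and bounded in the second factor. The families which meet $\operatorname{pr}\Sigma'$ form a closed set. We show that this set has empty interior.

Given $F$, the pairs $(t,y)$ with $(F(t,\cdot),y)\in\Sigma'$ form a compact set. So there are smooth functions $w_1,\ldots,w_L$ on $M$ such that the map
\[
(t,y,\epsilon)\mapsto\Bigl(F(t,\cdot)+\sum_j\epsilon_jw_j,\ y\Bigr)
\]
is transversal to $\Sigma$ at all points of the preimage of $\Sigma'$ with small $\epsilon\in\R^L$. Near these points the preimage of $\Sigma$ is a manifold of dimension at most $\dim X+L-c<L$. Its projection to $\R^L$ has measure zero.~$\square$

\

\emph{Proof of Theorem \ref{T2}\ }
By Theorem~\ref{T1} we may discard the non-transversal $f$. We work in a patch, near a point at which $f$ is transversal and all the $H_a$ vanish. There the map $(H_a)_{a=1}^s$ is a submersion with respect to $f$ alone.

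a) Take $s=1$. The set $\{H_1=0\}$ is a submanifold of $C(M)\times\R$ of codimension $k$, which gives the first assertion. By (\ref{dH}), $\partial_zH_1$ is positive definite, so the equation $\tr H_1=0$ determines $z$ as a smooth function of $f$. The remaining $k-1$ equations have independent differentials, which gives the second assertion.

b) A reducible eigenspace has $k\ge2$, so by a) and Lemma~\ref{families} there are none for generic $f$. Now let $s$ eigenspaces be irreducible. The zero set of a nonzero polynomial in $z_1,\ldots,z_s$ is a finite union of submanifolds $Z'\subset\R^s$ of positive codimension. The set
\[
\{H_1=\ldots=H_s=0,\ (z_1,\ldots,z_s)\in Z'\}
\]
is a submanifold of $C(M)\times\R^s$ of codimension at least $s+1$. There are only countably many rational polynomials, so Lemma~\ref{families} completes the proof.~$\square$

\

\emph{Proof of Theorem \ref{T3}\ }
Let $\mathbf{m}(\lambda)$ be the complex multiplicity of $\lambda$ as an eigenvalue of $D$. By (\ref{mult}) and (\ref{irred}), irreducibility of $V(f,\lambda)$ means the following.
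\begin{itemize}
\item
If $n$ is even, then $\mathbf{m}(\lambda)=\mathbf{m}(-\lambda)$ equals $2$ for $n\equiv2,4$ and $1$ for $n\equiv0,6\pmod8$.
\item
If $n\equiv1\pmod4$, then $\mathbf{m}(\lambda)+\mathbf{m}(-\lambda)=2$. The two summands are equal, so both are $1$.
\item
If $n\equiv3\pmod8$, then $\mathbf{m}(\lambda)+\mathbf{m}(-\lambda)=2$. Both summands are even, so one is $2$ and the other is $0$.
\item
If $n\equiv7\pmod8$, then $\mathbf{m}(\lambda)+\mathbf{m}(-\lambda)=1$.
\end{itemize}
So a)--c) follow from part b) of Theorem~\ref{T2}.

If a) fails for an eigenvalue $\lambda$, then $V(f,|\lambda|)$ contains two isomorphic irreducible submodules. By (\ref{dimSym}) we then have $\dim\Sym V\ge\beta+2$. By part a) of Theorem~\ref{T2} this happens on a set of codimension at least $\beta+1$, and Lemma~\ref{families} gives the last assertion.~$\square$

\

\emph{Proof of Theorem \ref{T4}\ }
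The irreducible $\cS$-modules are listed in Appendix~\ref{app}. Each of them is supported on a single pair $E_p\oplus E_{n-1-p}$, or on $E_p$ if $n=2p+1$. Its component in $E_p$ has dimension one, except when $n=2p+1\equiv1\pmod4$, where the dimension is two. So a) and b) follow from part b) of Theorem~\ref{T2}.

The nonzero spectrum on $q$-forms is the union of the coexact spectra in degrees $q$ and $q-1$. These two degrees belong to the same pair only when $q=n/2$. This gives the last assertion.~$\square$

\begin{remark}
The generic properties in Theorems \ref{T3} and \ref{T4} also hold on a residual set in the space of all metrics. Indeed, isolated eigenvalues and the associated spectral projections depend continuously on the metric. So having a reducible eigenspace with eigenvalue in $[1/j,j]$ is a closed condition. The same is true of a given polynomial relation between eigenvalues in $[1/j,j]$ whose mutual distances are at least $1/j$. Each of these closed sets has empty interior, since its complement is dense in every conformal class.
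\end{remark}

For $n=3$, part b) of Theorem~\ref{T3} confirms the expectation of \cite{CDV} in a strong form. The positive and the negative spectra of the massless Dirac operator agree in two asymptotic terms, but generically not one nonzero eigenvalue has a mirror image. This is so even in a conformal class, such as that of the round sphere, which contains a metric with symmetric spectrum. By part a) of Theorem~\ref{T4}, the operator curl has the same property.

\section{Bibliographic review}
\label{review}

The codimension of the set of symmetric or Hermitian matrices with a multiple eigenvalue was found by von Neumann and Wigner \cite{NW} in 1929. In 1972 Arnold \cite{Ar} conjectured that the same count governs families of membranes. Colin de Verdi\`ere \cite{CdV} formulated the corresponding transversality hypothesis for the Laplacian and showed that it can fail for particular metrics.

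Generic simplicity for scalar operators was proved by Uhlenbeck \cite{Uh} in 1976, see also Bando and Urakawa \cite{BU}. Greilhuber and Kepplinger \cite{GK} proved that for the scalar Laplacian transversality fails only on a set of infinite codimension. Their theorem is the model for our Theorem~\ref{T1}. Recently F\"urst, Hekkelman and Leimbach \cite{FHL} proved that the generic scalar spectrum is linearly independent over $\mathbb{Q}$, and Morozov and Shelukhin \cite{MS} studied generic simplicity in the presence of a finite symmetry group.

For the Dirac operator, the first variation of an eigenvalue was computed by Bourguignon and Gauduchon \cite{BG}. Dahl \cite{Da} proved generic simplicity, in the quaternionic sense, in dimensions two and three. His argument uses conformal changes and depends on the spinor bundle having quaternionic rank one. We know of no earlier result of this kind for $n\ge4$. The eigenvalue zero is a separate problem: Ammann, Dahl and Humbert \cite{ADH} showed that for a generic metric its multiplicity is the least allowed by the index theorem.

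Examples of asymmetric spectra have been available since the introduction of the eta invariant by Atiyah, Patodi and Singer \cite{APS}. Downes, Levitin and Vassiliev \cite{DLV} produced asymmetry on the 3-torus by a second order perturbation of the flat metric. These results do not exclude symmetric pairs of eigenvalues.

For differential forms, Millman \cite{Mi} observed that eigenvalues in the middle degree have even multiplicity. Enciso and Peralta-Salas \cite{EP} proved generic simplicity on 3-manifolds. Gier and Hislop \cite{GH} proved that on 5-manifolds the eigenvalues on coexact 2-forms are generically double. We are not aware of earlier results covering all dimensions and degrees.

Several ingredients of our proof have antecedents elsewhere. Extracting information from the interaction of many perturbations is the method of higher order linearisation in inverse problems \cite{KLU}. Isolating a term by passing to complex null momenta is familiar from the calculation of scattering amplitudes \cite{BCFW}. The identity in Step 2 of the proof for forms is a version of the duality between reciprocal media in homogenisation theory, which goes back to Keller \cite{Ke}. Covering a zero set by regular level sets of derivatives is a standard device of singularity theory.

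\appendix

\section{The two operators}
\label{app}

Our references for spin geometry are \cite{LM} and \cite{Fr}.

\

\textbf{Property 1: conformal covariance.}
With the usual identification of spinor bundles, the Dirac operator of the metric $e^{2f}g$ is $e^{-(n+1)f/2}A\,e^{(n-1)f/2}$. Multiplication by $e^{nf/2}$ is a unitary map from the $L^2$ space of $e^{2f}g$ to that of $g$, and it turns this operator into (\ref{Af}).

On $q$-forms the corresponding unitary map is multiplication by $e^{(n-2q)f/2}$. It turns $d$ on $p$-forms into
\[
e^{(n-2p-2)f/2}\,d\,e^{-(n-2p)f/2},
\]
and it turns the Hodge star of $e^{2f}g$ into that of $g$. This gives (\ref{Af}) for Operator 2.

\

\textbf{Property 2: modules for Operator 1.}
For even $n$ the bundle $E\otimes\C$ is the sum of $2^{n/2}$ copies of the complex spinor bundle. For odd $n$ it contains $2^{(n-1)/2}$ copies of each of the two complex spinor bundles, on which $A$ acts as $D$ and as $-D$. Hence
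\begin{equation}
\label{mult}
\dim_\R V(f,\lambda)=2^{\lfloor n/2\rfloor}\times
\begin{cases}
\mathbf{m}(\lambda)&\text{if $n$ is even},\\
\mathbf{m}(\lambda)+\mathbf{m}(-\lambda)&\text{if $n$ is odd}.
\end{cases}
\end{equation}
An irreducible real $\Cl_n$-module has dimension
\begin{equation}
\label{irred}
2^{\lfloor n/2\rfloor}\times
\begin{cases}
2&\text{if }n\equiv1,2,3,4,5\pmod8,\\
1&\text{if }n\equiv0,6,7\pmod8,
\end{cases}
\end{equation}
and its commutant has real dimension $\beta$. The module is unique unless $n\equiv3\pmod4$. In that case there are two, distinguished by the sign of the central volume element, and in $V(f,\lambda)$ they correspond to the eigenvalues $\lambda$ and $-\lambda$ of $D$.

For every metric, $\mathbf{m}(\lambda)=\mathbf{m}(-\lambda)$ unless $n\equiv3\pmod4$. If $n\equiv2,3,4\pmod8$, a quaternionic structure commutes with $D$ and $\mathbf{m}(\lambda)$ is even.

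\

\textbf{Property 3: modules for Operator 2.}
On $q$-forms we have $*\delta=(-1)^qd*$ and $\delta*=(-1)^{q+1}{*d}$. These identities show that the orthogonal map (\ref{J}) commutes with $A$. It also commutes with $\Theta$, anticommutes with $\Gamma$, and satisfies $J^2=(-1)^{p(n-p)+p+1}$ on $E_p$.

So each pair $E_p\oplus E_{n-1-p}$ with $p<(n-1)/2$ contributes to $\cS$ the algebra of real $2\times2$ matrices. If $n=2p+1$, then $J^2=(-1)^{p+1}$ on $E_p$. This summand contributes $\R\oplus\R$ when $n\equiv3\pmod4$ and $\C$ when $n\equiv1\pmod4$. In the first case the two irreducible modules correspond to the positive and the negative eigenvalues of the operator curl, $*d$.

\end{document}
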